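# ℚ-conic bundle germs, ternary quadratic forms and general elephants

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mori and Prokhorov classified ℚ-conic bundle germs over a singular base. We classify the germs over a smooth base by ternary quadratic forms, with no restriction on the central fibre or on the indices. As a consequence we prove Reid's general elephant conjecture for all ℚ-conic bundle germs. We also replace the conditional converse in the theorem of Mori and Prokhorov on reducible fibres by an exact normal form.

## 1. Introduction

A *ℚ-conic bundle germ* is a projective morphism $f\colon X\to (Z,o)$ from a complex threefold with terminal singularities to a normal surface germ, such that $f_*\mathcal O_X=\mathcal O_Z$, all fibres are curves, and $-K_X$ is $f$-ample. Put $C=f^{-1}(o)_{\rm red}$.

### Known results

Germs with singular base were classified by Mori and Prokhorov, in [MP1] for irreducible $C$ and in [MP2] for reducible $C$. The equations in [MP2] contain unspecified terms, and they define a ℚ-conic bundle provided that a certain quotient is terminal.

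Over a smooth base, equations are known in index one [Cu] and index two [MP1, §12]. Germs with irreducible $C$ and one non-Gorenstein point are surveyed in [MP4]. For reducible $C$ there is a rough classification [MP6].

Reid's general elephant conjecture (see [Re] and [P1, Conjecture I]) predicts that a general member of $|-K_X|$ has Du Val singularities. It is known in three cases:

- $C$ is irreducible [MP1, MP3];
- $Z$ is singular [MP2] (see [MP5, Theorem 1.2]);
- every component of $C$ contains at most one point of index $>2$ [MP5].

To my knowledge, the general case has remained open.

### New results

Let $Z=(\mathbb C^2,o)$, $R=\mathbb C\{u,v\}$ and $\mathfrak m=(u,v)$. For a quadratic form $q=\sum q_{ij}x_ix_j$ in three variables over $R$, put
$$Y_q=\{q=0\}\subset\mathbb P^2\times Z,\qquad B_n=\operatorname{Sym}^nR^3/q\cdot\operatorname{Sym}^{n-2}R^3 .$$
We allow $q\equiv0 \bmod \mathfrak m$, in which case the central fibre of $Y_q$ is $\mathbb P^2$. Two forms are *equivalent* if they differ by $\mathrm{GL}_3(R)$, a unit factor and an automorphism of $Z$. Consider the following conditions.

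- **(D)** $\det q$ is nonzero and has no multiple factor.
- **(E)** The ideal $J$ of $2\times2$ minors of $q$ is not contained in $\mathfrak m^4$, and there are no coordinates $u,v$ with $J\subset(u,v^2)^3$.
- **(T)** Every divisor $S$ over $o$ with discrepancy $a(S,Y_q)=0$ is *polar*. This means that some rational function has a pole along $S$ and, near the generic point of the centre of $S$ on $Y_q$, is regular outside the central fibre.

**Theorem A.**

1. *If $q$ satisfies* (D) *and* (E)*, then $Y_q$ is normal with canonical singularities, and $\bigoplus_n B_n^{**}$ is a finitely generated $R$-algebra. The threefold $X_q=\operatorname{Proj}\bigoplus_nB_n^{**}$ has canonical singularities, one-dimensional fibres over $Z$, and ample $-K$.*
2. *The map $q\mapsto X_q$ is a bijection from the equivalence classes of forms satisfying* (D), (E), (T) *to the isomorphism classes of ℚ-conic bundle germs with smooth base.*
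3. *Such a germ is Gorenstein if and only if $q\not\equiv0\bmod\mathfrak m$. Otherwise the coefficients of $q$ generate the ideal $(u,v^k)$ in suitable coordinates, and $k=\sum b$. The sum is over the points $\frac1r(1,-1,b)$, $0<b\le r/2$, of the basket of $X_q$.*

**Theorem B.** *For every ℚ-conic bundle germ, a general member of $|-K_X|$ is a normal surface with Du Val singularities.*

**Theorem C.** *The ℚ-conic bundle germs with singular base and reducible central fibre are exactly the quotients of*
$$\{\,y_1^2-y_2^2=u\,y_4,\quad y_2^2-y_3^2=h(u,v)\,y_4\,\}\subset\mathbb P(1,1,1,2)\times\mathbb C^2$$
*by $\sigma\colon(y_1,y_2,y_3,y_4;u,v)\mapsto(-y_1,-y_2,y_3,-y_4;-u,-v)$, where $h(-u,-v)=-h(u,v)$ and $uh(u+h)$ is nonzero without multiple factors.*

*If $\partial_vh(0)\ne0$, we may take $h=v$, and the non-Gorenstein point is $\frac14(1,1,3)$. In particular there is only one germ of this type. Otherwise the point is of type $cAx/4$.*

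Theorem A is independent of the earlier classifications of non-Gorenstein germs, and so is Theorem B over a smooth base. Theorem C builds on [MP2].

Condition (T) concerns finitely many divisors, and Section 5 gives a terminating procedure for checking it. It is automatic or explicit except when a certain pencil of conics has a fixed line. I do not reduce that last case to a finite list. Example 5.3 shows that terminality there can depend on comparing a ratio of exponents with the golden ratio.

The hypersurface $Y_q$ was used by Prokhorov [P2, §3] to show that $X$ is Gorenstein when the discriminant has multiplicity at most $2$. The main new step here is Proposition 3.1, which controls $Y_q$ when it is not flat over $Z$.

### Conventions

We shrink $Z$ freely. For a space $V$ over $Z$, we write $V^\circ$ for the part over $Z\setminus\{o\}$. By relative GAGA, spaces projective over $Z$ are also regarded as projective $R$-schemes, and affine charts are meant in this sense. "Du Val" and "cDV" include smooth points. A general member of $|-K_X|$ is defined by a general element of a finite-dimensional space generating $f_*\mathcal O(-K_X)$.

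We use the following form of negativity.

**(N)** *On a normal threefold projective and surjective over $Z$, a ℚ-Cartier divisor that is supported over $o$ and nef on the central fibre is $\le0$.*

This follows by restricting to a general very ample divisor, on which the curves over $o$ have negative definite intersection matrix.

## 2. The form of a germ

Call a projective morphism $f\colon X\to Z$ a *model* if $X$ is a normal threefold, $f_*\mathcal O_X=\mathcal O_Z$, all fibres are curves, $-K_X$ is ℚ-Cartier and ample, and $X^\circ$ is smooth. The ℚ-conic bundle germs over $Z$ are exactly the terminal models.

**Lemma 2.1.** *A model $X$ determines a form $q$ with $X^\circ\simeq Y_q^\circ$, uniquely up to $\mathrm{GL}_3(R)$ and units. This form satisfies* (D)*, and $X=\operatorname{Proj}\bigoplus B_n^{**}$. Conversely, if $q$ satisfies* (D)*, then $Y_q^\circ$ is smooth and $q$ has rank $\ge2$ on $Z^\circ$.*

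*Proof.* The central fibre has codimension two in $X$. Hence the modules $A_n=f_*\mathcal O(-nK_X)$ are reflexive, and therefore free.

Over $Z^\circ$, the morphism is an ordinary conic bundle, embedded in $\mathbb P(A_1)$ by $-K_X$ [Cu]. So $A_1\simeq R^3$. The kernel of $\operatorname{Sym}^2A_1\to A_2$ is reflexive of rank one, so it has a generator $q$. Then $X^\circ=Y_q^\circ$ and $A_n=B_n^{**}$. Ampleness of $-K_X$ gives $X=\operatorname{Proj}\bigoplus A_n$. Uniqueness follows from $\omega_{Y_q}^{-1}\simeq\mathcal O(1)$.

If $\det q$ had a multiple factor, diagonalising $q$ at its general point would exhibit a singular point of $Y_q^\circ$. Conversely, under (D) the differential of $\det q$ is nonzero at each zero of $\det q$ in $Z^\circ$. There $q$ has rank $2$ and $Y_q$ is smooth. ∎

Let $q$ satisfy (D) and put $Y=Y_q$. Take a projective resolution $p\colon W\to Y$ that is an isomorphism over $Z^\circ$ and whose reduced central fibre $\sum S$ is a simple normal crossing divisor. Put $H=p^*\mathcal O(1)$.

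After choosing $W$, make a general constant linear change of $x_1,x_2,x_3$. Let $T\in|H|$ be the divisor $x_3=0$. By Bertini, $T$ is smooth, $T+\sum S$ has simple normal crossings, and $\Gamma=\{x_2=0\}\subset T$ contains no curve over $o$.

The line $x_3=0$ is not a component of any fibre over $Z^\circ$. Hence $T^\circ\to Z^\circ$ is the double cover
$$\tau^2=\beta,\qquad \beta=q_{12}^2-q_{11}q_{22},$$
where $\tau=(q_{11}x_1+q_{12}x_2)/x_2$. Since $T^\circ$ is smooth, $\beta$ is reduced. Thus $\bar T=\{\tau^2=\beta\}$ is normal, and we have a resolution $\varphi\colon T\to\bar T$.

Now suppose that $q$ is the form of a model $X$, and choose $W$ with a morphism $\pi\colon W\to X$. A nonzero $s\in R^3$ is a section of both $-K_X$ and $H$, and
$$\pi^*\operatorname{div}_X(s)=\operatorname{div}_W(s)+\sum m_SS. \tag{1}$$
The numbers $m_S$ do not depend on $s$. They are nonnegative because $R^3$ generates $H$. It follows that
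$$K_W+H\sim_{\mathbb Q}\sum\bigl(a(S,X)-m_S\bigr)S. \tag{2}$$

## 3. A discrepancy inequality

**Proposition 3.1.** *Let $X$ be a model with form $q$. Let $w$ be a monomial valuation of $R$ with coprime positive integer weights $w(u),w(v)$. Put $d=\min w(q_{ij})$ and $n=w(J)$, and assume $n>0$. Let $\varepsilon=1$ if $n$ is even, and $\varepsilon=2$ if $n$ is odd. Then some exceptional divisor $S$ over $X$ satisfies*
$$a(S,X)+1\le\varepsilon\Bigl(w(u)+w(v)-\frac{n-d}2\Bigr). \tag{3}$$

*Proof.* Choose $W$ so that it also maps to the weighted blow-up $Z_w$ of $Z$. Since the coordinates $x_i$ are general, $w(q_{11})=d$ and $w(\beta)=n$. In particular $\beta\in\mathfrak m$, so $\bar T$ has a single point over $o$. Let $\iota$ be its covering involution.

The extensions of $w$ to the function field of $\bar T$ are $e$ and $\iota e$, possibly equal. They have ramification index $\varepsilon$. Their centres on $T$ dominate the exceptional curve of $Z_w$, so they are $\varphi$-exceptional curves. We denote these curves by the same letters.

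Let $\bar\Gamma=\varphi_*\Gamma$, and write Mumford's numerical pull-back as
$$\varphi^*\bar\Gamma=\Gamma+\sum_{e'}\gamma_{e'}e' .$$
The coefficient $\gamma_{e'}$ depends only on $\bar\Gamma$ and on the valuation $e'$.

Over $Z^\circ$, the curve $\Gamma$ is given by $x_2=x_3=q_{11}=0$. So its push-forward to $Z$ is $\operatorname{div}(q_{11})$, and
$$\bar\Gamma+\iota\bar\Gamma=\operatorname{div}_{\bar T}(q_{11}).$$
Therefore $\gamma_e+\gamma_{\iota e}=\varepsilon d$. After exchanging $e$ and $\iota e$ if necessary,
$$\gamma_e\le\varepsilon d/2. \tag{4}$$

By transversality, $e$ lies in exactly one component $S$ of the central fibre of $W$, and it has multiplicity one in $S|_T$. Restrict (2) to $T$ and use negative definiteness of the exceptional curves. This gives $a(e,\bar T)=a(S,X)-m_S$. Since $du\wedge dv/\tau$ generates $\omega_{\bar T}$, we obtain
$$a(S,X)-m_S+1=\varepsilon\bigl(w(u)+w(v)-n/2\bigr). \tag{5}$$

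Finally, (1) shows that
$$\pi^*(-K_X)|_T\ \equiv\ \Gamma+\sum m_{S'}S'|_T\ \equiv\ \sum m_{S'}S'|_T-\sum\gamma_{e'}e'$$
over $\bar T$. The left side is nef and the right side is $\varphi$-exceptional. So the right side is $\le0$, and in particular $m_S\le\gamma_e$. Together with (4) and (5), this proves (3). ∎

**Corollary 3.2.** *The form of a terminal model satisfies* (E).

*Proof.* The right side of (3) must exceed $1$.

Take weights $(1,1)$ and suppose $n\ge4$. Since $n\ge2d$, we have $n-d\ge2$ for even $n$, and $n-d\ge3$ for odd $n$. In both cases the right side of (3) is at most $1$, a contradiction. Hence $J\not\subset\mathfrak m^4$, and so some $q_{ij}\notin\mathfrak m^2$.

Now take weights $(2,1)$ in arbitrary coordinates. Then $d\le2$. If $J\subset(u,v^2)^3$, then $n\ge6$. So $n-d\ge4$ for even $n$, and $n-d\ge5$ for odd $n$. Again the right side of (3) is at most $1$. ∎

## 4. Proofs of Theorems A and B

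In this section $q$ satisfies (D) and (E).

**Lemma 4.1.** *$Y$ is normal and has canonical singularities.*

*Proof.* By (E), some $q_{ij}\notin\mathfrak m^2$. So the hypersurface $Y$ is smooth in codimension one, hence normal.

*Step 1: $\bar T$ is Du Val.* For reduced $\beta$, the surface $\tau^2=\beta$ is Du Val unless $\beta\in\mathfrak m^4$, or $\beta\in(u,v^2)^3$ in some coordinates [KM, §4.2]. Up to a constant, $\beta=\xi^{t}(\operatorname{adj}q)\xi$ for a general $\xi\in\mathbb C^3$. As $\xi$ varies, these functions generate $J$.

Only the case $\operatorname{ord}J=3$ needs an argument, and we may assume that the cubic part of $\beta$ is a cube for general $\xi$. By Gauss's lemma, this cubic part is $c(\xi)\,\ell(\xi;u,v)^3$ with polynomials $c$ and $\ell$. It has degree $2$ in $\xi$, so $\ell$ does not depend on $\xi$. The only ideal of the form $(u,v^2)^3$ that could contain $\beta$ is then the fixed ideal $((\ell)+\mathfrak m^2)^3$. By (E), it does not contain $\beta$ for general $\xi$.

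*Step 2: $Y$ is canonical outside a finite set.* The surface $D=Y\cap\{x_3=0\}$ is a hypersurface in $\mathbb P^1\times Z$ with trivial dualising sheaf. It is normal, because $D^\circ$ is smooth and $q_{11},q_{12},q_{22}$ do not all lie in $\mathfrak m^2$. Hence $D\to\bar T$ is crepant and $D$ is Du Val.

So $Y$ is cDV, and thus canonical, along $D$ [KM, §5.3]. The non-canonical locus of $Y$ is a closed subset of $\mathbb P^2\times\{o\}$ that misses a line. It is therefore finite.

*Step 3.* By Step 2, $\mathcal N=\omega_Y/p_*\omega_W$ has finite length. Let $g\colon Y\to Z$ be the projection. Grauert–Riemenschneider vanishing gives an exact sequence
$$0=g_*\omega_Y\to g_*\mathcal N\to R^1(gp)_*\omega_W .$$
The last sheaf is torsion-free by Kollár's theorem ([Ko]; see [Ta] for the analytic case). So $\mathcal N=0$. Since $Y$ is Gorenstein, it is canonical. ∎

**Lemma 4.2.** *There is a model $X$ with form $q$.*

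*Proof.* If $q\not\equiv0\bmod\mathfrak m$, take $X=Y$.

Otherwise we use small ℚ-factorialisations, the minimal model program for klt pairs with big boundary, and log canonical models of klt pairs of log general type. These exist for projective morphisms of analytic spaces [Fu, Theorems 1.7, 1.8, 1.24].

Let $Y'\to Y$ be a small ℚ-factorialisation, and let $P\subset Y'$ be the transform of $\mathbb P^2\times\{o\}$. The divisor $-K_{Y'}$ is free and big over $Z$. So there is a big boundary $\Delta\sim_{\mathbb Q}-K_{Y'}$ such that $(Y',\Delta+\delta P)$ is klt for small rational $\delta>0$.

Run the minimal model program for $K_{Y'}+\Delta+\delta P\sim_{\mathbb Q}\delta P$. It changes nothing over $Z^\circ$. By (N) it must contract $P$. So its output $(Y'',\Delta'')$ has one-dimensional fibres.

For small rational $\delta'>0$, the pair $(Y'',(1+\delta')\Delta'')$ is klt. Its log canonical class is the big class $-\delta'K_{Y''}$. Let $X$ be its log canonical model. Then $-K_X$ is ample and $X^\circ=Y^\circ$. The map $Y''\dashrightarrow X$ extracts no divisor, so the fibres of $X$ are curves. ∎

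**Proof of Theorem A(1).** By Lemma 2.1, the model $X$ of Lemma 4.2 is $X_q$, and the algebra is finitely generated. We have $K_W+H\sim\sum a(S,Y)S$. Comparing with (2) and applying (N) gives
$$a(S,X)=a(S,Y)+m_S . \tag{6}$$
Both terms on the right are nonnegative, so $X$ is canonical. ∎

**Proof of Theorem A(2).** By Lemma 2.1 and Corollary 3.2, it remains to show that $X=X_q$ is terminal if and only if (T) holds.

Let $X_i\subset X$ and $Y_i\subset Y$ be the loci where the section $x_i$ does not vanish. Both are affine. Since $X$ is normal and its central fibre has codimension two,
$$\mathcal O(X_i)=\mathcal O(Y_i^\circ)=\bigcup_n\bigl(\mathcal O(Y_i):\mathfrak m^n\bigr). \tag{7}$$

Let $S$ be a divisor over $o$, which we may assume to lie on $W$. Choose $i$ such that $S$ has a centre on $Y_i$. By (1) with $s=x_i$, we have $m_S=0$ if and only if $S$ has a centre on $X_i$. This in turn means that $\operatorname{ord}_S\ge0$ on the ring (7). The formation of that ring commutes with localisation on $Y_i$. Hence $m_S>0$ if and only if $S$ is polar.

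By (6), $X$ is terminal if and only if $m_S>0$ whenever $a(S,Y)=0$. This is (T). ∎

**Proof of Theorem B.** The case of a singular base is known [MP2]. Let the base be smooth. By Corollary 3.2 and Lemma 4.1, $Y$ is canonical.

Let $s$ be a general section, and put $D_X=\operatorname{div}_X(s)$ and $D_W=\operatorname{div}_W(s)$. By Bertini, $D_W$ is smooth and transversal to $\sum S$. By (1) and (6),
$$K_W+D_W=\pi^*(K_X+D_X)+\sum a(S,Y)S,\qquad a(S,Y)\ge0 .$$
So $(X,D_X)$ is plt. Since $X$ has isolated singularities, $D_X$ is normal and klt [KM, 5.50, 5.51]. Its canonical divisor is trivial by adjunction, so it is Du Val. ∎

Theorem A(3) will follow from a more precise formula. Let $\lambda_n$ be the length of the cokernel of the transpose of $q\colon\operatorname{Sym}^{n-2}R^3\to\operatorname{Sym}^nR^3$. A bar denotes the least nonnegative residue modulo $r$.

**Proposition 4.3.** *If $X_q$ is terminal with basket $\{\frac1r(1,-1,b)\}$, then*
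$$\lambda_n=\sum_{(r,b)}\ \sum_{j=1}^n\frac{j^2\,b(r-b)-\overline{jb}\,(r-\overline{jb})}{2r}.$$

*Proof.* By (D), at each point of $Z^\circ$ the matrices $M^tq+qM$, $\partial_uq$ and $\partial_vq$ span all symmetric matrices. So the tangent space to the equivalence class of $q$ has finite codimension. By the finite determinacy theorem [Da, Br], that class is determined by a finite jet of $q$.

Replace $q$ by its $(N-1)$-jet plus a general term of degree $N\gg0$ in $u,v$. This defines a hypersurface $\bar Y\subset\mathbb P^2\times\mathbb P^2$. By Bertini, away from $o$ it is a conic bundle with smooth total space. Let $\bar X$ be the relative Proj of the double duals of the direct images of $\mathcal O(-nK_{\bar Y})$. This projective threefold agrees with $X_q$ near the fibre over $o$, and with $\bar Y$ elsewhere.

For $n\ge0$, the higher direct images of $\mathcal O(-nK)$ vanish on both threefolds by Kawamata–Viehweg vanishing. By local duality,
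$$\chi(\bar X,-nK)-\chi(\bar Y,-nK)=\operatorname{length}(B_n^{**}/B_n)=\operatorname{length}\operatorname{Ext}^1_R(B_n,R)=\lambda_n .$$
Reid's Riemann–Roch formula [Re, §10] gives
$$\chi(\bar X,-nK)=\frac{-K^3}2\sum_{j=1}^nj^2+(2n+1)-\sum_{(r,b)}\sum_{j=1}^n\frac{\overline{jb}\,(r-\overline{jb})}{2r}.$$
The same formula without the last term holds for $\bar Y$. Subtract the two formulas, and use $\lambda_1=0$ to eliminate $K_{\bar X}^3-K_{\bar Y}^3$. ∎

**Proof of Theorem A(3).** If $q\not\equiv0\bmod\mathfrak m$, then $X_q=Y_q$ is Gorenstein. Otherwise the ideal of coefficients is $\mathfrak m$-primary by (D), and it is not contained in $\mathfrak m^2$ by (E). So it equals $(u,v^k)$ in suitable coordinates. Proposition 4.3 gives $k=\lambda_2=\sum b$. In particular the basket is nonempty. ∎

## 5. Checking condition (T)

By the proof of Theorem A(2), every divisor with $a(S,X)=0$ has a centre on some $X_i$. These charts have trivial canonical sheaf. So (T) holds exactly when the three rings (7) have only isolated cDV singularities.

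Each ring (7) is obtained from $\mathcal O(Y_i)$ by iterating $\mathcal O\mapsto\mathcal O[(\mathcal O:\mathfrak m)]$. The process stops because the ring (7) is finitely generated. The steps are a version of unprojection [PR], and often they need not be carried out.

**Lemma 5.1.** *Let $q$ satisfy* (D) *and* (E)*. Let $U$ be a normal affine $R$-scheme of finite type with trivial canonical sheaf and $U^\circ\simeq X_i^\circ$ over $Z$.*

1. *If the central fibre of $U$ is a curve, then $U=X_i$.*
2. *Suppose that $U$ is canonical and its central fibre has pure dimension two. Let $S$ be a divisor over $o$ with a centre on $X_i$ and $a(S,X)=0$. Then the centre of $S$ on $U$ is a non-cDV closed point, near which the central fibre is not the zero set of one function.*

*Proof.* We have $\mathcal O(U)\subset\mathcal O(U^\circ)=\mathcal O(X_i)$, with equality in case 1.

In case 2, a generator of $\omega_U$ also generates $\omega_{X_i}$, so $a(S,U)=0$. Suppose that the central fibre is the zero set of a function $h$ near the generic point of the centre of $S$. Then $1/h$ has a pole along $S$ and lies in the localisation of $\mathcal O(U^\circ)$ at that centre. This is impossible, since $S$ has a centre on $X_i$.

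Such an $h$ exists whenever the centre has positive dimension. Indeed, the local ring is then a discrete valuation ring or a rational surface singularity, and so it has finite class group [Li, §17]. Finally, a cDV point is not the centre of a divisor of discrepancy zero [KM, §5.3]. ∎

Let $q\equiv0\bmod\mathfrak m$ satisfy (D) and (E). Its coefficients generate an ideal $(u,v^k)$, so we can write
$$q=uQ+v^kQ',$$
where the reductions $Q_0,Q_0'$ modulo $\mathfrak m$ span a pencil of conics. Call a base point of this pencil *critical* if it is a singular point of $Q_0$ and, when $k=1$, also of $Q_0'$.

**Proposition 5.2.**

1. *Condition* (T) *can fail only for divisors centred at critical points that are not cDV points of $Y$.*
2. *Suppose that the pencil has no fixed line. Then* (T) *holds if and only if, at each critical point, the differentials of $Q-tv^k$ and $Q'+tu$ are independent for general $t\in\mathbb C$, and do not both vanish for any $t$. The differentials are taken in an affine chart of $\mathbb P^2\times Z$.*

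*Proof.* (1) Apply Lemma 5.1 to $U=Y_i$. Where $Q_0\neq0$, the central fibre is the zero set of $v$. Where $Q'_0\ne0$, it is the zero set of $u$.

At a non-critical base point, the quadratic part of the equation of $Y$ has a term mixing $u,v$ with the coordinates of $\mathbb P^2$. It has no term in the latter coordinates alone. So it has rank $\ge2$, and $Y$ is of type $cA$.

(2) The complete intersection $\{Q=tv^k,\ Q'=-tu\}\subset\mathbb P(1,1,1,2)\times Z$ is a model with form $q$, so it is $X_q$. The stated condition says that along the affine $t$-line over each critical point, $X_q$ has only isolated hypersurface singularities. This is necessary for terminality.

Conversely, the condition implies that the quadratic part of the equation of $Y$ at the critical point is a nonzero form in $u,v$. If this form has rank two, then $Y$ is $cA$. Suppose that it equals $\ell^2$.

If $k=1$, the cubic part restricted to $\ell=0$ is $\ell'G$. Here $\ell'$ is a linear form in $u,v$ complementary to $\ell$, and $G|_{\ell'=0}$ is a nonzero member of the pencil. This is not a cube, so $Y$ is $cD$.

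If $k\ge2$, then $dQ$ is a multiple of $du$. The rank of the two differentials is then independent of $t$, so $X_q$ is smooth along the line. ∎

For instance, suppose that $q\equiv0\bmod\mathfrak m$ and the conics in the linear part of $q$ have no common singular point. Then $J\not\subset\mathfrak m^3$ and there are no critical points. So (D) alone guarantees that $X_q$ is a non-Gorenstein ℚ-conic bundle germ.

**Example 5.3.** *For $l\ge k\ge1$, let*
$$q_{k,l}=u\,xy+v^kxz+v^ly^2+u^3z^2 .$$
*If $l/k>(1+\sqrt5)/2$, then $X_{q_{k,l}}$ is terminal. If $(k,l)$ is $d$ times one of the Fibonacci pairs $(1,1),(2,3),(5,8),(13,21),\dots$, then it is terminal if and only if $d=1$.*

The ratios of these Fibonacci pairs increase to $(1+\sqrt5)/2$, so the threshold is sharp. The recursion below resembles Mori's division algorithm [Mo2].

*Proof.* We have $\det q=-(u^5+v^{2k+l})/4$ and $u^2\in J$, so (D) and (E) hold. The only critical point is $(0:0:1)$. Let $M_{k,l}$ be the smooth variety
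$$\{u(xy+u^2)+v^k(x+v^{l-k}y^2)=0\}\setminus\{u=v=0\}\subset\mathbb A^4 .$$
By (7), we must decide whether $\operatorname{Spec}\mathcal O(M_{k,l})$ is terminal.

The function $t=(xy+u^2)/v^k=-(x+v^{l-k}y^2)/u$ is regular on $M_{k,l}$. Eliminating $x$ identifies $M_{k,l}$ with the part outside $\{u=v=0\}$ of
$$u(u-ty)=v^kt+v^{l-k}y^3 . \tag{8}$$

*Case $l=k$.* The central fibre of (8) is the $t$-axis, so Lemma 5.1(1) applies. For $k\ge2$ the whole axis is singular. For $k=1$ there is a single singular point, of type $cA$. So we have terminality if and only if $k=1$.

*Case $l\ge2k$.* Adjoin $s=(u-ty)/v^k$ in the same way and eliminate $t$. We obtain
$$u(1-sy)+v^{l-2k}y^4-sv^k=0 .$$
If $l=2k$, the central fibre is a curve of smooth points. If $l>2k$, it is a plane, and every point on it is smooth or $cA$. In both cases Lemma 5.1 gives terminality.

*Case $k<l<2k$.* Adjoin $s=(u-ty)/v^{l-k}$ and eliminate $u$. We obtain
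$$y^3-sty+v^{2k-l}t-v^{l-k}s^2=0,$$
and the removed locus becomes $\{y=v=0\}$. After rescaling the variables, this gives $M_{k,l}\simeq M_{2k-l,\;l-k}$.

The last step decreases $k$ and sends $\rho=l/k$ to $(\rho-1)/(2-\rho)$. This function is increasing on $(1,2)$ and fixes the golden ratio. So any pair above the golden ratio eventually reaches the case $l\ge2k$. The step also sends each listed Fibonacci pair to the preceding one, so their multiples end at $(d,d)$. ∎

## 6. Proof of Theorem C

By [MP2, Theorem 1.3], a germ with singular base and reducible central fibre has the form $X'/\sigma$. Here $X'\subset\mathbb P(1,1,1,2)\times\mathbb C^2$ is a $\sigma$-stable ℚ-conic bundle germ given by
$$Q_1=g_1y_4,\qquad Q_2=g_2y_4 .$$
The $g_i$ lie in $\mathfrak m$, and the $Q_i$ are quadratic forms in $y_1,y_2,y_3$ over $R$ with $Q_i\equiv y_i^2-y_3^2\bmod\mathfrak m$.

**The normal form.** The scheme $\{Q_1=Q_2=0\}\subset\mathbb P^2_R$ is $\sigma$-stable. It consists of four sections through the points $(\pm1:\pm1:1)$. A unique element of $\mathrm{PGL}_3(R)$ sends each section to the constant section through the same point. This element has a unique lift to $\mathrm{SL}_3(R)$ congruent to the identity. By uniqueness, the lift commutes with $\sigma$.

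After this change of coordinates, $Q_1$ and $Q_2$ generate the module of conics through the four constant points. So $X'$ is given by
$$y_1^2-y_2^2=g\,y_4,\qquad y_2^2-y_3^2=h\,y_4, \tag{9}$$
and $\sigma$-stability forces $g$ and $h$ to be odd.

The fibres away from the origin are conics, so $g$ and $h$ have no common zero there. The form of $X'$ is therefore $hy_1^2-(g+h)y_2^2+gy_3^2$. By Lemma 2.1 and Corollary 3.2, $gh(g+h)$ is nonzero and reduced, and $(g,h)\not\subset\mathfrak m^2$.

**Terminality.** Conversely, take any odd $g,h$ with these two properties. The central fibre of (9) consists of four reduced lines through $P'=(0:0:0:1;0,0)$, and $\sigma$ preserves none of them. So (9) is a model that is smooth outside $P'$, and $\sigma$ acts freely outside $P'$. The quotient has base of type $A_1$ and two central components. It is a ℚ-conic bundle germ exactly when the image of $P'$ is terminal.

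In the chart $y_4=1$, this image is the isolated singularity
$$\{z_1^2-z_2^2=g,\ \ z_2^2-z_3^2=h\}/\boldsymbol\mu_4,\qquad\operatorname{wt}(z_1,z_2,z_3,u,v)=(1,1,3,2,2).$$
The action is free outside the origin.

We use the following part of the classification of terminal singularities ([Mo1], [KSB, §6], [Re, §6]). Suppose that $\boldsymbol\mu_4$ acts with weights $(1,1,3,2)$ on an isolated hypersurface singularity, freely outside the singular point, and that the equation has weight $2$. Then the quotient is terminal if and only if the equation can be put equivariantly in the form $x^2+y^2+\phi(z,v)$ with $\operatorname{wt}(x,y)=(1,3)$. This is the type $cAx/4$.

Suppose that $g\in\mathfrak m^2$. Then $g\in\mathfrak m^3$, since $g$ is odd, and we may take $u=h$. The cover becomes
$$z_1^2-z_2^2=g(z_2^2-z_3^2,v).$$
It is singular, and its quadratic part does not involve the variable $z_3$ of weight $3$. So the quotient is not terminal.

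Suppose that $g\notin\mathfrak m^2$. Take $u=g$, and let $\lambda u+\mu v$ be the linear part of $h$. The cover becomes
$$z_3^2-z_2^2+h(z_1^2-z_2^2,v)=0 .$$
If $\mu\ne0$, we may take $v=h$, and the quotient is $\frac14(1,1,3)$. If $\mu=0$, the quadratic part is $z_3^2+\lambda z_1^2-(1+\lambda)z_2^2$. It involves variables of both weights $1$ and $3$. By the equivariant Morse lemma, the quotient is terminal of type $cAx/4$. ∎
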